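\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\newcommand{\GCat}{\textnormal{Gray-Cat}}
\newcommand{\twocat}{\textnormal{2-Cat}}
\newcommand{\Cat}{\textnormal{Cat}}
\newcommand{\Set}{\textnormal{Set}}
\newcommand{\TCat}{{\otimes}\textnormal{-Cat}}
\newcommand{\Seg}{\textnormal{Seg}}
\newcommand{\Ch}{\textnormal{Ch}}
\newcommand{\ob}{\textnormal{ob}\,}
\newcommand{\op}{\textnormal{op}}
\newcommand{\m}[1]{\mathcal{#1}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{Defi}[equation]{Definition}
\newtheorem{nota}[equation]{Notation}
\newtheorem{example}[equation]{Example}
\newtheorem{rem}[equation]{Remark}

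\begin{document}

\title{Semistrict 4-categories via factorisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a symmetric monoidal structure on the category of Gray-categories by factoring the map from the funny tensor product to the cartesian product, and prove that the categories enriched in it have the same homotopy theory as weak 4-categories. In particular every weak 4-category is equivalent to such an enriched category. The factorisation singles out the strictly invertible 2-cells. We show that the usual presentation by multiplicative interchange cells, which does not, fails to be associative. The main technical tool is an asphericity theorem for free $(\infty,2)$-categories.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

By the coherence theorem of Gordon, Power and Street \cite{GPS}, every weak 3-category is equivalent to a category enriched in $\twocat$ with its Gray tensor product. Weak 3-categories can thus be handled by ordinary enrichment, once the base is given the right tensor product. It is natural to ask whether this continues. Is there a monoidal structure on the category $\GCat$ of Gray-categories and Gray-functors whose enriched categories account for all weak 4-categories?

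The search for such semistrict 4-categories goes back to Baez and Neuchl \cite{BN}. Crans \cite{Crans} proposed a tensor product defined by generators and relations. Bourke and Gurski \cite{BGobs} showed that no suitable tensor product can be biclosed. Miranda \cite{Miranda} and Bourke and Lobbia \cite{BL1,BL2} have since enriched in more general bases, such as skew monoidal categories, and obtained several notions of semistrict 4-category. We know of no published proof that any of these notions captures all weak 4-categories. The semistrictification theorems of Paoli \cite{Paoli} and of Chanavat and Hadzihasanovic \cite{CH} hold in all dimensions, but concern structures of a different kind.

Our starting point is the observation, due to Lack and developed in \cite{BG}, that the Gray tensor product of 2-categories is obtained by factoring the map $A\star B\to A\times B$ from the funny tensor product. The right class there consists of the 2-functors which lift 2-cells uniquely. For Gray-categories we take the Gray-functors which lift 3-cells and \emph{strictly invertible} 2-cells uniquely. This answers the question.

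\begin{mainthm}
The resulting factorisation
\[
A\star B\longrightarrow A\otimes B\longrightarrow A\times B
\]
defines a symmetric monoidal structure on $\GCat$, and its second map is a trivial fibration. Localising the category of $(\GCat,\otimes)$-enriched categories at the weak equivalences gives the $\infty$-category of weak 4-categories.
\end{mainthm}

The restriction to invertible 2-cells does two things. The remaining 2-cells of $A$ and $B$ are not made to commute in $A\otimes B$, so the Eckmann--Hilton argument does not apply to them. At the same time the interchange cells of $A\otimes B$, being invertible, can still be recognised when we go on to form $(A\otimes B)\otimes C$, and this is what makes $\otimes$ associative. Proposition~\ref{prop:notassoc} shows that the presentation by multiplicative interchange cells alone is not associative. As we understand it, that result applies to the tensor product of \cite{Crans}.

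By a weak 4-category we mean a $(4,4)$-category in the sense of Tamsamani and Simpson, or equivalently of iterated $\infty$-categorical enrichment. We make no comparison with Trimble's algebraic tetracategories, and no claim about dimensions above four.

There are three sections. The first is independent of the others, and proves that the spaces of 2-cells in a free $(\infty,2)$-category are aspherical. The second constructs $\otimes$. The third uses the first to cover each weak 4-category by a Gray-category, builds an enriched category from this cover, and deduces the equivalence of homotopy theories.

\section{Free $(\infty,2)$-categories and positive braids}

A \emph{2-computad} $\Sigma$ consists of a directed graph of objects and generating 1-cells, together with a set of generating 2-cells $\alpha$. Each $\alpha$ has a source $s\alpha$ and a target $t\alpha$, which are parallel paths, possibly empty. We write paths in diagrammatic order, and $|w|$ for the length of $w$.

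\begin{Defi}
Let $F\Sigma$ be the category enriched in simplicial sets which is freely generated by a vertex for each generating 1-cell and an edge $s\alpha\to t\alpha$ for each generating 2-cell $\alpha$.
\end{Defi}

We view the homs of $F\Sigma$ in the Joyal model structure, so that each presents an $\infty$-category. The goal of this section is the following result.

\begin{thm}\label{thm:aspherical}
Each $F\Sigma(x,y)$ presents a $(2,1)$-category. That is, every component of each of its mapping spaces is aspherical.
\end{thm}

The proof is modelled on Deligne's proof of the asphericity of braid arrangements \cite{Deligne}, with a filtration in the style of \cite{BB}. Cube chains are due to Ziemia\'nski \cite{Zie}, and the confluence of the exchange moves below was studied by Delpeuch and Vicary \cite{DV}. Positive braids already appear in Gray's work on his tensor product \cite{Gray}.

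\subsection{Cube chains}

Fix $x$ and $y$, and put $T=F\Sigma(x,y)$. An \emph{$r$-cube} is a composable word
\[
w_0\alpha_1w_1\cdots\alpha_rw_r
\]
from $x$ to $y$, where the $w_i$ are paths and the \emph{coordinates} $\alpha_i$ are generating 2-cells. Its faces are obtained by replacing some coordinates by their sources or targets. Replacing all by their sources, or all by their targets, gives the source or target of the cube.

The category of $p$-simplices of $F\Sigma$ is free on the generating 1-cells and the pairs $(\alpha,\tau)$ with $\tau\colon[p]\to[1]$ surjective. A nondegenerate $p$-simplex of $T$ is therefore a cube with an ordered partition of its coordinates into $p$ nonempty blocks. In particular, faces of nondegenerate simplices are nondegenerate.

\begin{Defi}
A \emph{chain} from $u$ to $v$ is a sequence of cubes of positive dimension leading from $u$ to $v$, the target of each being the source of the next. An ordered partition of the coordinates of each cube of a chain $c$ determines a chain $c'$ of faces, by traversing the blocks in order. We call these partitions a \emph{refinement} $c'\to c$. Chains and refinements form a category $\Ch(u,v)$.
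\end{Defi}

\begin{lem}\label{lem:chains}
The mapping space of $T$ from $u$ to $v$ is equivalent to the nerve of $\Ch(u,v)$.
\end{lem}
\begin{proof}
By Dugger and Spivak \cite[Theorem 5.2]{DS}, the mapping space is equivalent to the nerve of the category of necklaces $\Delta^{n_1}\vee\dots\vee\Delta^{n_l}\to T$ from $u$ to $v$. Call a necklace nondegenerate if each of its beads is a nondegenerate simplex of $T$. Applying the Eilenberg--Zilber lemma to each bead gives every necklace a nondegenerate quotient. Since faces of nondegenerate simplices of $T$ are nondegenerate, every map to a nondegenerate necklace factors uniquely through this quotient. The nondegenerate necklaces thus form a reflective subcategory, which has the same homotopy type.

A nondegenerate necklace is precisely a refinement $c'\to c$. A map into it from another one is injective, and is specified by adding joints and omitting vertices. This amounts to a factorisation $c'\to d'\to d\to c$, where $d'\to d$ is the second necklace. The subcategory is therefore the twisted arrow category of $\Ch(u,v)$, whose nerve is equivalent to that of $\Ch(u,v)$.
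\end{proof}

Refinement preserves the sum $r$ of the dimensions of the cubes in a chain, and from now on we fix $r$.

\subsection{The action of positive braids}

Let $B^+$ be the positive braid monoid on $\sigma_1,\dots,\sigma_{r-1}$. We use the following facts \cite{Garside,Deligne}. The monoid $B^+$ embeds in the braid group, and any two elements have a least common multiple $\beta\vee\gamma$ with respect to left divisibility. Each permutation $\rho$ has a positive lift $\tilde\rho$, given by any reduced word. For $J\subseteq\{1,\dots,r-1\}$, let $\mathfrak S_J$ be the group generated by the transpositions $(j,j+1)$ with $j\in J$. The left divisors of $\Delta_J=\bigvee_{j\in J}\sigma_j$ are the $\tilde\rho$ with $\rho\in\mathfrak S_J$.

An \emph{edge path} is a chain $D$ of $r$ cubes of dimension one. If one of its steps is $w\alpha w'$, we say that this step is $\alpha$ at \emph{position} $|w|$. Put $\delta\alpha=|t\alpha|-|s\alpha|$. Suppose that steps $i$ and $i+1$ are $\alpha$ at position $p$ and $\beta$ at position $q$. If $q\geq p+|t\alpha|$, these two steps traverse a unique 2-cube, left coordinate first. We then define $D\sigma_i$ by traversing the right coordinate first, so that it has $\beta$ at position $q-\delta\alpha$ followed by $\alpha$ at position $p$. Otherwise $D\sigma_i$ is undefined.

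\begin{lem}\label{lem:action}
These moves define a partial right action of $B^+$ on edge paths. If $D\beta$ and $D\gamma$ are defined then so is $D(\beta\vee\gamma)$.
\end{lem}
\begin{proof}
If $|i-j|\geq2$ then $\sigma_i$ and $\sigma_j$ involve disjoint steps. So $D\sigma_i\sigma_j$ and $D\sigma_j\sigma_i$ are each defined just when both $D\sigma_i$ and $D\sigma_j$ are, and are then equal.

Now let steps $i,i+1,i+2$ be $\alpha_1,\alpha_2,\alpha_3$ at positions $p_1,p_2,p_3$. The conditions for $D\sigma_i$ and $D\sigma_{i+1}$ to be defined are
\[
p_2\geq p_1+|t\alpha_1|,\qquad p_3\geq p_2+|t\alpha_2|.
\]
The word $\sigma_i\sigma_{i+1}\sigma_i$ requires these two conditions together with $p_3\geq p_1+|t\alpha_1|$. The word $\sigma_{i+1}\sigma_i\sigma_{i+1}$ requires the same two together with $p_3-\delta\alpha_2\geq p_1+|t\alpha_1|$. In each case the third condition follows from the other two. Both words then produce $\alpha_3,\alpha_2,\alpha_1$ at positions $p_3-\delta\alpha_1-\delta\alpha_2$, $p_2-\delta\alpha_1$ and $p_1$. This proves the first claim, and the second when $\beta$ and $\gamma$ are generators.

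In general we argue by induction on the length of $\mu=\beta\vee\gamma$. We may suppose that $\beta=\sigma_i\beta'$ and $\gamma=\sigma_j\gamma'$. Then $\nu=\sigma_i\vee\sigma_j$ is defined on $D$ and divides $\mu$. The inductive hypothesis at $D\sigma_i$, applied to $\beta'$ and $\sigma_i^{-1}\nu$, shows that $\beta\vee\nu$ is defined on $D$. Likewise $\gamma\vee\nu$ is. The inductive hypothesis at $D\nu$, applied to $\nu^{-1}(\beta\vee\nu)$ and $\nu^{-1}(\gamma\vee\nu)$, shows that $\mu$ is.
\end{proof}

A chain determines an edge path $D$, by traversing each cube from left to right. It also determines the set $J$ of those $j$ for which steps $j$ and $j+1$ lie in the same cube. This identifies chains with the pairs $(D,J)$ such that $D\sigma_j$ is defined for all $j\in J$. Indeed, if some consecutive steps traverse a cube $w_0\alpha_1\cdots\alpha_mw_m$ from left to right, the move exchanging the last of them with the next step is defined just when that step acts inside $w_m$.

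The refinements of $(D,J)$ correspond to the cosets $\rho\,\mathfrak S_{J'}$ in $\mathfrak S_J$, for $J'\subseteq J$. If $\rho$ is the shortest element of its coset, the refined chain is $(D\tilde\rho,J')$. Under composition of refinements the permutations multiply and their lengths add, so their positive lifts multiply too.

\begin{proof}[Proof of Theorem~\ref{thm:aspherical}]
Call a pair $y=(D,\beta)$ of an edge path and an arbitrary braid a \emph{vertex}. For $\gamma\in B^+$ defined on $D$, put $y\gamma=(D\gamma,\beta\gamma)$, and write $y\preceq y\gamma$. Let $P$ be the poset of pairs $(y,J)$ with $(D,J)$ a chain, in which $(y\tilde\rho,J')\leq(y,J)$ for each refinement as above. The projection from $P$ to the category of chains is a covering. By Lemma~\ref{lem:chains} it suffices to show that each component of $P$ is contractible.

The elements below $(y,J)$ form the face poset of a product of permutohedra of dimension $|J|$. The vertices of this polytope lie between $y$ and $y\Delta_J$. For a vertex $z$ let
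\[
P_z=\{(y,J): y\Delta_J\preceq z\},
\]
a downward closed subset of $P$. By Lemma~\ref{lem:action}, any two vertices in the same component have a common upper bound for $\preceq$. Each component is therefore a directed union of sets $P_z$, and it suffices to show that $P_z$ is contractible.

If $y\preceq z$ then $z=y\gamma_y$ for a unique $\gamma_y\in B^+$. Let $P_z^n$ consist of those $(y,J)\in P_z$ for which $\gamma_y$ has length at most $n$. This set is downward closed, and $P_z^0$ is a point. Suppose that $\gamma_y$ has length $n\geq1$, and let $J(y)$ be the nonempty set of $j$ such that $\sigma_j$ divides $\gamma_y$. Then $(y,J)$ belongs to $P_z$ just when $\Delta_J$ divides $\gamma_y$, that is, when $J\subseteq J(y)$. These elements are the faces of the polytope $(y,J(y))$ which contain $y$. All its other faces lie in $P_z^{n-1}$.

Thus the nerve of $P_z^n$ is obtained from that of $P_z^{n-1}$ by attaching polytopes of positive dimension, each along the union of its faces which miss a given vertex. That union is contractible, so $P_z^{n-1}\to P_z^n$ is a homotopy equivalence. Hence $P_z$ is contractible.
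\end{proof}

\section{Tensor products of Gray-categories}

In this section we construct the monoidal structure, after fixing some notation.

\begin{nota}\label{nota:pullback}
A Gray-category $A$ has an underlying category $A_{\leq1}$ and an underlying sesquicategory $A_{\leq2}$. For parallel 1-cells $u$ and $v$, the 2-cells $u\Rightarrow v$ and the 3-cells between them form a category $A(u,v)$. Categories and 2-categories are regarded as Gray-categories whose higher cells are identities. The inclusion of categories is left adjoint to $(-)_{\leq1}$.

For $i=1,2$ the functor $(-)_{\leq i}$ has a right adjoint, which inserts a unique higher cell between each parallel pair, and so preserves colimits. Given $\varphi\colon C\to A_{\leq i}$ we obtain by pullback a Gray-category $\varphi^*A$. It has $(\varphi^*A)_{\leq i}=C$, and its higher cells are taken from $A$. A Gray-functor $T\to\varphi^*A$ amounts to a compatible pair of maps $T_{\leq i}\to C$ and $T\to A$.
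\end{nota}

We use Lack's combinatorial model structure on $\GCat$ \cite{LackGray}. Its weak equivalences are the triequivalences, and every object is fibrant. The generating cofibrations are the maps $\partial D_d\to D_d$ for $0\leq d\leq4$, where $D_d$ is the free $d$-cell, $\partial D_d$ is a parallel pair of $(d-1)$-cells, and $D_4=D_3$. So the trivial fibrations are the maps which are surjective on objects, full on 1-cells and 2-cells, and fully faithful on each $A(u,v)$. A fibration induces an isofibration on each $A(u,v)$, and a weak equivalence induces an equivalence.

\begin{Defi}
The \emph{funny tensor product} $A\star B$ is the pushout of $A\times\ob B$ and $\ob A\times B$ under $\ob A\times\ob B$.
\end{Defi}

This is a symmetric monoidal structure with unit $1$, and the evident maps $A\star B\to A\times B$ give the identity functor an oplax symmetric monoidal structure \cite{Weber}. If $f\colon A\to A'$ is bijective on objects, the definition shows that
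\begin{equation}\label{eq:funny}
f\star B\ \text{ is a pushout of }\ f\times\ob B.
\end{equation}

\begin{Defi}
Let $\m M$ be the class of Gray-functors $p\colon A\to B$ such that, for all parallel 1-cells $u$ and $v$,
\begin{itemize}
\item the functor $A(u,v)\to B(pu,pv)$ is fully faithful, and
\item $p$ is a bijection from the invertible 2-cells $u\Rightarrow v$ to the invertible 2-cells $pu\Rightarrow pv$.
\end{itemize}
Here and below, \emph{invertible} means strictly invertible. Let $\m E$ be the class of maps left orthogonal to $\m M$.
\end{Defi}

\begin{lem}\label{lem:ofs}
The pair $(\m E,\m M)$ is an orthogonal factorisation system. The maps in $\m E$ are isomorphisms on underlying categories. The class $\m E$ is closed under $\star$, and $\m M$ is closed under $\times$ and under filtered colimits.
\end{lem}
\begin{proof}
The class $\m M$ consists of the maps right orthogonal to $\partial D_3\to D_3$ and to the inclusion of $\partial D_2$ in the free invertible 2-cell. These are maps between finitely presentable objects of a locally finitely presentable category. This gives the first claim and the claims about $\m M$.

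The right adjoint of $(-)_{\leq1}$ sends every functor into $\m M$. So for $f\in\m E$ the functor $f_{\leq1}$ is orthogonal to every functor, and is therefore invertible. Finally $\m E$ is closed under coproducts, pushouts and composition, hence under $\star$ by \eqref{eq:funny}.
\end{proof}

We now apply the factorisation theorem of Bourke and Gurski \cite[Theorem 1.6]{BG}. It concerns a category with two symmetric monoidal structures, related by an oplax symmetric monoidal structure on the identity functor, and with a factorisation system $(\m E,\m M)$. If the first tensor product preserves $\m E$ and the second preserves $\m M$, then factoring the comparison maps gives a third symmetric monoidal structure, for which both factors are again oplax symmetric monoidal.

\begin{thm}\label{thm:tensor}
The $(\m E,\m M)$-factorisation $A\star B\to A\otimes B\to A\times B$ defines a symmetric monoidal structure on $\GCat$ with unit $1$, and $\otimes$ preserves filtered colimits. In
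\[
A_1\star\dots\star A_k\longrightarrow A_1\otimes\dots\otimes A_k\longrightarrow A_1\times\dots\times A_k
\]
the first map is in $\m E$, and the second is in $\m M$ and is a trivial fibration.
\end{thm}
\begin{proof}
The monoidal structure exists by Lemma~\ref{lem:ofs} and the theorem just quoted. It preserves filtered colimits because $\star$ and $\times$ do, and both classes are closed under them. The assertions about $k$ factors follow by induction from the case $k=2$, so it remains to show that $p\colon A\otimes B\to A\times B$ is a trivial fibration.

On underlying categories $p$ agrees with $A\star B\to A\times B$, so it is bijective on objects and full on 1-cells. Let $u$ and $v$ be parallel 1-cells, and let $(\alpha,\beta)\colon pu\Rightarrow pv$. Whiskering and composing $\alpha$ and $\beta$ in $A\star B$ gives a 2-cell $u'\Rightarrow v'$ over $(\alpha,\beta)$, with $pu'=pu$ and $pv'=pv$. As $p\in\m M$ there are invertible 2-cells $u\Rightarrow u'$ and $v'\Rightarrow v$ over identities. The composite of the three lifts $(\alpha,\beta)$. Lastly $p$ is fully faithful on 3-cells, again because it is in $\m M$.
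\end{proof}

\begin{example}
The tensor product $D_1\otimes D_1$ is the square commuting up to an invertible 2-cell. It follows from \cite{BGobs} that $\otimes$ is not closed.

Suppose instead that $A$ and $B$ each have one object, one 1-cell and a free monoid of 2-cells. Then no 2-cell of $A\star B$ or $A\times B$ is invertible except the identity. Hence $A\otimes B=\varphi^*(A\times B)$ for the comparison $\varphi\colon(A\star B)_{\leq2}\to(A\times B)_{\leq2}$, and its monoid of 2-cells is the free product of the given ones.
\end{example}

One might expect to obtain a tensor product more directly, by adjoining interchange cells which are multiplicative in each variable. We show that this fails. The calculation is related to the folklore argument against closedness recalled in \cite{BGobs}.

\begin{prop}\label{prop:notassoc}
Let $\odot$ be an operation on Gray-categories such that $(A\odot B)_{\leq2}$ is obtained from $(A\star B)_{\leq2}$ by adjoining a 2-cell $R_{f,g}$ in the square spanned by each pair of 1-cells $f\in A$ and $g\in B$, subject to the following relations.
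\begin{enumerate}
\item $R_{f,g}$ is an identity if $f$ or $g$ is.
\item $R_{ff',g}$ is the pasting of $R_{f,g}$ and $R_{f',g}$, and likewise in the second variable.
\item Optionally, $R_{f,g}$ and $R_{f',g'}$ satisfy strict interchange whenever $ff'$ and $gg'$ are defined.
\end{enumerate}
Then $([2]\odot[1])\odot[1]$ and $[2]\odot([1]\odot[1])$ are not isomorphic.
\end{prop}
\begin{proof}
Suppose that $A_{\leq2}$ and $B_{\leq2}$ are free on 2-computads. Using (1) and (2), we can eliminate every $R_{f,g}$ in which $f$ or $g$ is not a generator. The remaining relations all arise from a composable pair of non-identity 1-cells in each of $A$ and $B$. They equate words of the same length, which is at least two.

If $A$ or $B$ is $[1]$ there are no such relations. The underlying sesquicategories of $[1]\odot[1]$ and $([2]\odot[1])\odot[1]$ are therefore free, and so are their hom-categories.

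Now let $f,f'$ generate $[2]$, and let $g,g'$ be composable generators of $[1]\odot[1]$. Expanding $R_{ff',gg'}$ first in one variable and then in the other gives two words of length four, in which $R_{f,g}$ and $R_{f',g'}$ occur in opposite orders. The indecomposable 2-cells of $[2]\odot([1]\odot[1])$ are the whiskered generators, and these are distinct. So one of its hom-categories has an arrow with two factorisations into indecomposables, and is not free.
\end{proof}

\begin{rem}
The proof applies unchanged if a second family of cells is adjoined in the opposite direction. As we understand it, the presentation in Proposition~\ref{prop:notassoc} is the part of the presentation in \cite{Crans} lying in dimensions at most two. If so, the tensor product defined there is not part of a monoidal structure, contrary to the main theorem of that paper. We have not identified the step of its proof which is affected, and nothing below depends on this remark.
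\end{rem}

\begin{Defi}
A \emph{$\otimes$-category} is a category enriched in $(\GCat,\otimes)$, and we write $\TCat$ for the category of these. A $\otimes$-functor is a \emph{weak equivalence} if it is a weak equivalence on each hom and is surjective on objects up to equivalence. Two objects are equivalent when there are 1-cells between them in both directions whose composites are biequivalent to identities.
\end{Defi}

We speak of \emph{$\star$-categories} in the same way. Every $\otimes$-category has an underlying $\star$-category.

\section{Segal categories and strictification}

The aim of this section is to compare $\otimes$-categories with weak 4-categories. We first recall the results that we need about the latter.

Let $\m C_n$ be the $\infty$-category of $(n,n)$-categories. Thus $\m C_0=\Set$, and $\m C_{n+1}$ consists of the $\infty$-categories enriched in $\m C_n$ \cite{GH}. These agree with the $n$-categories of Tamsamani and Simpson \cite{Haugseng}.

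For a set $S$, let $\Delta_S$ be the category of nonempty strings $(x_0,\dots,x_k)$ in $S$ and simplicial operators. Given a functor $X$ on $\Delta_S^{\op}$, we abbreviate $X(x_0,\dots,x_k)$ to $X_k$, and $\prod_iX(x_{i-1},x_i)$ to $X_1^k$. Assertions about these are meant for every string. For an $\infty$-category $\m V$ with finite products, $\Seg_S(\m V)$ consists of the functors $X\colon\Delta_S^{\op}\to\m V$ whose \emph{Segal maps} $X_k\to X_1^k$ are equivalences for all $k\geq0$.

A category $A$ with object set $S$, enriched in a monoidal category whose unit is terminal, has a \emph{nerve}
\[
NA(x_0,\dots,x_k)=A(x_0,x_1)\otimes\dots\otimes A(x_{k-1},x_k),
\]
which we abbreviate to $A^{\otimes k}$. Its inner faces are given by composition, its outer faces by projection and its degeneracies by identities. We write $N^\star$ for the nerve formed using $\star$.

We use the following facts.
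\begin{enumerate}
\item[(a)] Let $V$ be $\Cat$, or $\twocat$ with the Gray tensor product \cite{Lack2Cat}, or simplicial sets with the Joyal model structure. Let $\m V$ be its localisation. Then the nerve identifies the localisation of the $V$-categories with object set $S$ with $\Seg_S(\m V)$, and that of all $V$-categories with the $\m V$-enriched $\infty$-categories \cite{Haugseng}. In particular the inclusion $\twocat\to\GCat$ presents the inclusion $\m C_2\to\m C_3$.
\item[(b)] The Reedy model category of functors $\Delta_S^{\op}\to\GCat$ presents the $\infty$-category of functors $\Delta_S^{\op}\to\m C_3$ \cite[Section 7.9]{Cisinski}.
\item[(c)] The $\infty$-category $\Seg_S(\m C_3)$ is presentable. The evaluations $X\mapsto X(x,y)$ have left adjoints, preserve filtered colimits and jointly reflect equivalences. Letting $S$ vary, and inverting the fully faithful and essentially surjective maps, gives $\m C_4$ \cite{GH}.
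\end{enumerate}

Fix $S$, write $\m S=\Seg_S(\m C_3)$, and let $\m A$ be the category of $\otimes$-categories with object set $S$ and identity-on-objects $\otimes$-functors. By Theorem~\ref{thm:tensor} the nerve gives a functor $U\colon\m A\to\m S$. We can now state our main result.

\begin{thm}\label{thm:main}
The functor $U$ exhibits $\m S$ as the localisation of $\m A$ at the weak equivalences. Letting $S$ vary, it exhibits $\m C_4$ as the localisation of $\TCat$ at the weak equivalences.
\end{thm}

\subsection{Adjoining free cells}

By a \emph{diagram} we mean a functor $\Delta_S^{\op}\to\GCat$. It is \emph{reduced} if each $X(x)$ is $1$, and \emph{Segal} if its Segal maps are weak equivalences. For a simplicial set $K$ with vertices labelled by $S$ and a Gray-category $Z$, we write $K\cdot Z$ for the diagram of copowers. Let $\Lambda^r=d_0\Delta^r\cup d_r\Delta^r$, and put $X^{\Lambda^r}=X_{r-1}\times_{X_{r-2}}X_{r-1}$.

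\begin{Defi}
A \emph{Segal fibration} is a levelwise fibration $X\to Y$ of reduced Segal diagrams such that $X_r\to X^{\Lambda^r}\times_{Y^{\Lambda^r}}Y_r$ is a trivial fibration for all $r\geq2$.
\end{Defi}

\begin{lem}\label{lem:represent}
Let $Y$ be a reduced Segal diagram. Every map into $Y$ in $\m S$ is represented by a Segal fibration $X\to Y$. If $Y$ is Reedy fibrant we may take $X$ to be so.
\end{lem}
\begin{proof}
Choose a reduced Reedy fibrant replacement $Y\to Y'$, with $Y'=Y$ if possible. By (b) the given map is represented by a Reedy fibration $X'\to Y'$. Choose an object in each of the contractible Gray-categories $X'(x)$. Replacing $X'_k$ by the corresponding fibre of the fibration $X'_k\to\prod_iX'(x_i)$, we may suppose that $X'$ is reduced.

The maps $X'_r\to (X')^{\Lambda^r}$ and $Y'_r\to (Y')^{\Lambda^r}$ are fibrations, and are weak equivalences by the Segal condition. The fibration $X'_r\to (X')^{\Lambda^r}\times_{(Y')^{\Lambda^r}}Y'_r$ is therefore trivial. Put $X=X'\times_{Y'}Y$. The lifting properties pass to $X\to Y$, and $X\to X'$ is a weak equivalence by right properness.
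\end{proof}

Let $C$ be a $\star$-category with object set $S$. Write $C_0$ for the category whose arrows are the objects of the homs of $C$, and suppose that $C_0$ is free on a graph $\Gamma$. We regard its nerve $NC_0$ as a diagram of discrete Gray-categories.

Let $d$ be $1$ or $2$, and let $G$ be a family of maps $\theta\colon\partial D_d\to C(x_\theta,y_\theta)$. Define $C[G]$ by adjoining to the homs of $C$ a $d$-cell $a\theta b$ for each $\theta$ and all arrows $a,b$ of $C_0$ composable with it. Its boundary is that of $\theta$, whiskered by $a$ and $b$. Then $C[G]$ is a $\star$-category. A $\star$-functor out of it amounts to a $\star$-functor out of $C$, together with a $d$-cell filling the image of each $\theta$.

\begin{lem}\label{lem:free}
Let $p\colon X\to Y$ be a Segal fibration.
\begin{enumerate}
\item Any map $NC_0\to Y$ lifts to $X$, with any prescribed lifts of the edges of $\Gamma$.
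\item The map $N^\star C\to N^\star C[G]$ is a Reedy cofibration, and in each degree freely adjoins $d$-cells. In a commutative square from this map to $p$, any choice of lifts of the generators to the $X(x_\theta,y_\theta)$ extends to a diagonal filler.
\end{enumerate}
\end{lem}
\begin{proof}
In the nerve of a free category, the strings with a given composite $w$ of length $r$ correspond to the simplices of $\Delta^r$ containing both $0$ and $r$. So $NC_0$ is obtained from $\Gamma$ by attaching, in order of length, a copy of $\Delta^r$ along $\Lambda^r$ for each word of length $r\geq2$. This proves (1).

For (2), adjoin an edge $\theta\colon x_\theta\to y_\theta$ to $\Gamma$. Let $K_\theta$ consist of those strings in the resulting free category whose composite contains $\theta$ at most once. There is a map of diagrams $K_\theta\cdot\partial D_d\to N^\star C$, defined as follows. At $(w_1,\dots,a\theta b,\dots,w_k)$ it is the boundary of $a\theta b$ in the appropriate factor, placed at the objects $w_j$ in the others. At a string in $NC_0$ it is constant, and so extends to a constant map on $D_d$. By \eqref{eq:funny}, the map $N^\star C\to N^\star C[G]$ is the resulting pushout of the coproduct of the maps
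\begin{equation}\label{eq:attach}
NC_0\cdot D_d\ \cup\ K_\theta\cdot\partial D_d\longrightarrow K_\theta\cdot D_d .
\end{equation}
These are Reedy cofibrations, and adjoin one $d$-cell for each string containing $\theta$. As in (1), $K_\theta$ is obtained from $NC_0\cup\{\theta\}$ by attaching simplices along the $\Lambda^r$. The chosen lift defines the diagonal on the edge $\theta$, and it extends over these simplices because $p$ is a Segal fibration.
\end{proof}

For a diagram $W$ under $N^\star C$, we write $W[G]$ for its pushout along $N^\star C\to N^\star C[G]$. By \eqref{eq:attach}, the simplicial operators of $W[G]$ send each adjoined cell to an adjoined cell or to an identity.

\subsection{The existence of strict models}

We need two simple ways of producing strict structure.

\begin{lem}\label{lem:collapse}
Let $\m K$ be a class of invertible 3-cells in a Gray-category $Z$. Suppose that $\m K$ contains the identities, is closed under inverses, both compositions and whiskering, and has at most one member from any 2-cell to any other. Then there is a trivial fibration $Z\to Z/\m K$, the identity on underlying categories, which identifies just those 2-cells joined by $\m K$. It is universal among Gray-functors sending $\m K$ to identities.
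\end{lem}
\begin{proof}
Identify 2-cells joined by $\m K$, and identify each 3-cell $\xi$ with the composites $\kappa'\xi\kappa$ for $\kappa,\kappa'\in\m K$. By uniqueness in $\m K$, this defines a quotient of each $Z(u,v)$ for which the quotient map is a surjective equivalence. The remaining compositions and the whiskerings descend by the closure properties. The interchange 3-cells descend by their naturality, and the axioms are inherited from $Z$.
\end{proof}

Let $Y$ be a reduced diagram, and put $B(x,y)=Y(x,y)$. Suppose that we are given maps $\lambda_k\colon B^{\otimes k}\to Y_k$ over $B^k$. Define $m=d_1\lambda_2\colon B\otimes B\to B$, and define identities by $s_0\colon1\to B(x,x)$. The formulae for the nerve then give a map $\epsilon\colon B^{\otimes k}\to B^{\otimes l}$ for each face or degeneracy operator $\epsilon$.

\begin{lem}\label{lem:recognise}
Suppose that, for each $\epsilon$, the maps $\epsilon\lambda_k$ and $\lambda_l\epsilon$ are equal provided that they agree after composition with the Segal map $Y_l\to B^l$. Then $B$ is a $\otimes$-category and $\lambda\colon NB\to Y$ is a map of diagrams.
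\end{lem}
\begin{proof}
For outer faces and degeneracies the two maps into $B^l$ plainly agree, so $\lambda$ commutes with these operators. For an inner face $d_i$ only the $i$th component is in question. By the case of outer faces, it is on both sides the projection onto factors $i$ and $i+1$ followed by $m$. So $\lambda$ commutes with all the operators. Now
\[
m(m\otimes1)=d_1d_1\lambda_3=d_1d_2\lambda_3=m(1\otimes m),
\]
and the unit laws follow in the same way from $d_1s_0=1=d_1s_1$.
\end{proof}

The next result is where we use Theorem~\ref{thm:aspherical}. In it a Gray-category $H$ is viewed as a category enriched in $\twocat$, so that its nerve $NH$ is formed using the Gray tensor product of 2-categories.

\begin{prop}\label{prop:cover}
For each $X\in\m S$ there is a Gray-category $H$ with object set $S$, and a map $NH\to X$ in $\m S$, with the following properties. The sesquicategory $H_{\leq2}$ is free on a 2-computad. Each $H(x,y)\to X(x,y)$ is essentially surjective, both on objects and on each of its homs.
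\end{prop}
\begin{proof}
Discarding the cells of dimension at least two which are not equivalences, in each $X_k$, gives a Segal object $X'$ in $\infty$-categories. By (a) we may take $X'$ to be a category enriched in quasicategories. Let $\Sigma$ have a generating 1-cell for each vertex of each $X'(x,y)$. Let it have a generating 2-cell for each pair of parallel paths and each edge between their composites in $X'$. The evident map $F\Sigma\to X'$ has the required surjectivity properties.

By Theorem~\ref{thm:aspherical}, the nerve of $F\Sigma$ defines an object of $\Seg_S(\m C_2)$. By (a) this object is equivalent to $NH$ for some Gray-category $H$. Replacing $H$ by a cell complex, built from $S$ in order of dimension, makes $H_{\leq2}$ free.
\end{proof}

\begin{prop}\label{prop:exist}
Every object of $\m S$ is equivalent to $UB$ for some $\otimes$-category $B$.
\end{prop}
\begin{proof}
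Represent the object by a Reedy fibrant diagram $X$ for which $X\to1$ is a Segal fibration, and take $H$ as in Proposition~\ref{prop:cover}. We shall freely adjoin the 2-cells of $X$ to the homs of $H$, and take the 3-cells from $X$.

\emph{Step 1: the cover.} Let $C$ be the $\star$-category with homs $H(x,y)_{\leq1}$. By the main theorem of \cite{BG}, the underlying categories of $NH$ form the diagram $N^\star C$, and the Segal maps of $NH$ are locally fully faithful 2-functors. Since $H_{\leq2}$ is free, $C$ is obtained from the free category $C_0$ by adjoining cells with $d=1$. So $N^\star C$ is Reedy cofibrant by Lemma~\ref{lem:free}.

Represent $NH\to X$ by a span $NH\leftarrow Q\to X$ whose left leg is a Reedy trivial fibration. Lift $N^\star C\to NH$ to a map $\varphi\colon N^\star C\to Q$, and replace $Q$ by $\varphi^*Q$. Then $Q\to NH$ is a levelwise trivial fibration which is the identity on underlying categories. As $NH$ has only identity 3-cells, two parallel 2-cells of $Q_k$ are joined by a 3-cell just when they have the same image in $NH$. That 3-cell is unique and invertible.

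\emph{Step 2: the 2-cells.} Let $G$ have one member for each pair of parallel 1-cells in a hom $C(x,y)$ and each 2-cell between their images in $X(x,y)$. By Lemma~\ref{lem:free}, the map $Q\to X$ extends to a map $Q[G]\to X$ sending each generator to the 2-cell which indexes it. Let $\psi\colon Q[G]_{\leq2}\to X_{\leq2}$ be the underlying map, and put $Z=\psi^*X$. There are maps of diagrams $Q\to Z\to X$.

The map $Z(x,y)\to X(x,y)$ is essentially surjective on objects and on 1-cells by Proposition~\ref{prop:cover}. It is full on 2-cells by the choice of $G$, and fully faithful on 3-cells by construction. It is therefore a weak equivalence.

\emph{Step 3: the collapse.} A sesquicategory obtained by freely adjoining 2-cells has hom-categories obtained by freely adjoining arrows, namely the whiskered generators. Every 2-cell of $Z_k$ is thus uniquely a composite
\[
h_0\,t_1\,h_1\cdots t_n\,h_n
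\]
of 2-cells $h_i$ of $Q_k$ and whiskered generators $t_i$. The 2-cells of $(NH)[G]_k$ have the same description, with the $h_i$ in $(NH)_k$.

Let $\m K$ consist of the 3-cells $\kappa_0\,t_1\,\kappa_1\cdots t_n\,\kappa_n$ of $Z_k$ in which the $\kappa_i$ are 3-cells of $Q_k$. By Step 1 and the normal form, two 2-cells are joined by a member of $\m K$ just when they have the same image in $(NH)[G]_k$, and that member is unique. The class $\m K$ has the closure properties of Lemma~\ref{lem:collapse}, and is preserved by the simplicial operators. We obtain a reduced diagram $Y=Z/\m K$ and a levelwise trivial fibration $Z\to Y$, with
\[
Y_{\leq2}=(NH)[G]_{\leq2}.
\]

Put $B=Y_1$. We claim that the Segal maps $Y_k\to B^k$ are in $\m M$. They are fully faithful on 3-cells because those of $X$ are, as are the maps $Z\to X$ and $Z\to Y$. Next, the number of generators in a normal form is additive under composition. So the invertible 2-cells of $Y_k$ are exactly those of $(NH)_k$, and the second condition follows from Step 1.

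\emph{Step 4: the composition.} Regard $H$ as a $\star$-category. The canonical map $N^\star H\to NH$ gives a map $N^\star H[G]\to(NH)[G]$, which is the identity in degree one. On underlying sesquicategories its components are maps
\[
(B^{\star k})_{\leq2}\longrightarrow(Y_k)_{\leq2}
\]
over $(B^k)_{\leq2}$, and these commute with the simplicial operators. Because $Y_k\to B^k$ is fully faithful on 3-cells, they extend uniquely to Gray-functors $B^{\star k}\to Y_k$ over $B^k$. By orthogonality these extend uniquely to maps $\lambda_k\colon B^{\otimes k}\to Y_k$ over $B^k$.

The maps $\epsilon\lambda_k$ and $\lambda_l\epsilon$ of Lemma~\ref{lem:recognise} agree on $(B^{\star k})_{\leq2}$. If they also agree after composition with $Y_l\to B^l$, the same two uniqueness statements show that they are equal. Thus $B$ is a $\otimes$-category, and we have maps of diagrams
\[
NB\longrightarrow Y\longleftarrow Z\longrightarrow X.
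\]
The map $\lambda_k$ is an isomorphism on underlying categories, and its composite with $Y_k\to B^k$ is a trivial fibration. So $Y_k\to B^k$, being fully faithful on 3-cells, is a trivial fibration too. All four diagrams are therefore Segal. The three maps are weak equivalences in degree one, and hence in every degree.
\end{proof}

\subsection{Strictification of maps}

Call a map in $\m A$ a \emph{local fibration} if it is a fibration on each hom. We now prove a relative form of Proposition~\ref{prop:exist}, beginning with a special case.

\begin{prop}\label{prop:faithful}
Let $A$ be a $\otimes$-category, and let $p\colon X\to NA$ be a Segal fibration which is faithful on 3-cells in each degree. Then there is a local fibration $q\colon B\to A$ such that $UB\simeq X$ over $UA$.
\end{prop}
\begin{proof}
Let $C_0$ be the free category on the objects of the $X(x,y)$. The map $p$ determines a $\star$-functor $C_0\to A$, and by Lemma~\ref{lem:free} its nerve lifts to a map $NC_0\to X$ which is the identity on generators. Form $C$ by adjoining, for each parallel pair of arrows of $C_0$, a generator with $d=1$ for each 1-cell between their images in $X(x,y)$. The homs of $C$ are categories. Again $p$ determines a $\star$-functor $C\to A$, and the induced map $N^\star C\to NA$ lifts to a map $\varphi\colon N^\star C\to X$ taking each generator to the cell which indexes it. In degree one $\varphi$ is surjective on objects and full on 1-cells.

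Let $\m K$ consist of the invertible 3-cells of $X_k$ which $p$ sends to identities. As $p$ is faithful, Lemma~\ref{lem:collapse} applies, and factors $p$ as
\[
X\longrightarrow \overline X\stackrel{\overline p}{\longrightarrow}NA.
\]
The map $\overline p$ is a levelwise fibration. Indeed the generating trivial cofibrations may be taken to have cofibrant domains, since the generating cofibrations do \cite{Barwick}. So any lifting problem for $\overline p$ lifts along the trivial fibration $X\to\overline X$ to one for $p$. Moreover invertible 3-cells lift \emph{uniquely} along $\overline p$, because two lifts with the same source differ by a member of $\m K$.

Put $Y=\varphi^*\overline X$ and $B=Y_1$. The map $B(x,y)\to\overline X(x,y)$ is a trivial fibration, so its composite $q\colon B(x,y)\to A(x,y)$ with $\overline p$ is a fibration. For parallel 1-cells $u,v$ of $Y_k$, consider the square of categories
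\[
\begin{CD}
Y_k(u,v) @>>> \prod_iB(u_i,v_i)\\
@VVV @VVV\\
A^{\otimes k}(\overline pu,\overline pv) @>>> \prod_iA(qu_i,qv_i).
\end{CD}
\]
The horizontal maps are equivalences by the Segal condition, and the vertical maps lift isomorphisms uniquely. The comparison with the pullback is then an equivalence between two categories which lift isomorphisms uniquely over the same base, and so is an isomorphism.

It follows that $Y_k$ is the pullback, as in Notation~\ref{nota:pullback}, of $T_k=B^k\times_{A^k}A^{\otimes k}$ along a functor $C^{\star k}\to(T_k)_{\leq1}$. Since $N^\star C\to NA$ comes from a $\star$-functor, this functor also underlies the canonical map $B^{\otimes k}\to T_k$. We obtain a map $\lambda_k\colon B^{\otimes k}\to Y_k$ which is the identity on underlying categories, and which lies over both $B^k$ and $q^{\otimes k}\colon B^{\otimes k}\to A^{\otimes k}$.

In particular $q$ carries $m=d_1\lambda_2$ to the composition of $A$, and it preserves identities. Hence the maps $\epsilon\lambda_k$ and $\lambda_l\epsilon$ of Lemma~\ref{lem:recognise} agree after composition with $Y_l\to A^{\otimes l}$. They also agree on underlying categories, where both are the operator $\epsilon$ of $N^\star C$. By the description of $Y_l$ as a pullback, the hypothesis of that lemma holds. So $B$ is a $\otimes$-category and $q$ a $\otimes$-functor. Finally $NB\to\overline X\leftarrow X$ are maps of Segal diagrams over $NA$, and are weak equivalences in degree one.
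\end{proof}

\begin{cor}\label{cor:relative}
For every $\otimes$-category $A$ and every map $X\to UA$ in $\m S$, there is a local fibration $B\to A$ such that $UB\simeq X$ over $UA$.
\end{cor}
\begin{proof}
By Proposition~\ref{prop:exist} choose an equivalence $X\simeq UA'$. Products in $\m A$ are formed on homs and are preserved by $U$, so we obtain a map $X\to U(A\times A')$. Represent it by a Segal fibration. This is faithful on 3-cells, because its composite with the projection to $NA'$ is a weak equivalence. Now apply Proposition~\ref{prop:faithful}, and compose with the local fibration $A\times A'\to A$.
\end{proof}

It remains to deduce the equivalence of homotopy theories. The category $\m A$ is complete, and it is accessible because $\otimes$ preserves filtered colimits. It is therefore locally presentable \cite{AR}, and each evaluation $A\mapsto A(x,y)$ has a left adjoint. Given a map $\partial D_d\to A(x,y)$ we can thus \emph{attach a cell}, obtaining $A\to A[\alpha]$. A transfinite composite of such maps is a \emph{relative cell complex}, and $A$ is \emph{cellular} if the map to it from the initial object is one. By the small object argument, every map factors functorially as a relative cell complex followed by a map which is a trivial fibration on homs.

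The functor $U$ preserves the initial object. It also preserves filtered colimits, by (c) and the closure of triequivalences under filtered colimits. By (c) we can attach cells in $\m S$ too. We say that $U$ \emph{preserves} an attachment if the canonical map $(UA)[\alpha]\to U(A[\alpha])$ is an equivalence.

\begin{prop}\label{prop:cells}
The functor $U$ preserves every attachment of a cell to a cellular object. If $A$ is cellular and $B\to B'$ is a local fibration, then for each $f\colon A\to B'$ every lift of $Uf$ to $UB$ is homotopic over $UB'$ to the image of a lift of $f$.
\end{prop}
\begin{proof}
We use the following standard property of a model category. In a square from a cofibration of cofibrant objects to a fibration of fibrant objects, every diagonal filler in the localisation is homotopic, as a filler, to a strict one.

Suppose that $U$ preserves all the attachments used in building $A$. Then the second assertion holds for $A$. Indeed, we construct the lift and the homotopy together, one cell at a time. At an attachment, extending them is by adjunction a filling problem for $\partial D_d\to D_d$ against $B(x,y)\to B'(x,y)$, which the standard property solves. At limit stages we use that $U$ preserves filtered colimits.

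By transfinite induction it now suffices to show, for such an $A$, that any further attachment is preserved. Let $c\colon X\to U(A[\alpha])$ be the canonical map, where $X=(UA)[\alpha]$. By Corollary~\ref{cor:relative} there are a local fibration $q\colon B\to A[\alpha]$ and an equivalence $e\colon X\to UB$ with $Uq\circ e\simeq c$. By the previous paragraph, the restriction of $e$ to $UA$ is homotopic over $U(A[\alpha])$ to $Ug$, for some $g\colon A\to B$ over $A[\alpha]$.

The cell of $X$ then provides a filler in $\m C_3$ for the square
\[
\begin{CD}
\partial D_d @>>> B(x,y)\\
@VVV @VV{q}V\\
D_d @>{\alpha}>> A[\alpha](x,y)
\end{CD}
\]
whose top map is given by $g$. Replacing this by a strict filler extends $g$ to a section $s$ of $q$, and extends the homotopy to one from $Us\circ c$ to $e$. So $e^{-1}\circ Us$ is left inverse to $c$. It is also right inverse, because $c\circ e^{-1}\circ Us\simeq Uq\circ Us=1$.
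\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\m A_c$ be the full subcategory of cellular objects. By the functorial factorisation it has the same localisation as $\m A$. By Proposition~\ref{prop:cells}, the functor $U\colon\m A_c\to\m S$ preserves pushouts along relative cell complexes. It inverts exactly the weak equivalences, so the relative cell complexes which are weak equivalences are stable under pushout in $\m A_c$. With the relative cell complexes as cofibrations, $\m A_c$ is therefore a category of cofibrant objects, and $U$ is right exact.

We apply Cisinski's approximation theorem, in the form dual to \cite[Theorem 7.6.15]{Cisinski}. It states that a right exact functor such as $U$ induces an equivalence from the localisation provided that it reflects weak equivalences, and that every map $UA\to X$ is equivalent under $UA$ to the image of a map out of $A$. We have noted the first condition. For the second, write $X\simeq UB$ using Proposition~\ref{prop:exist}. Applying Proposition~\ref{prop:cells} to $B\to1$ realises the given map by a map $A\to B$. We then factor this as a relative cell complex followed by a weak equivalence. This proves the first assertion.

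Now let $S$ vary. Both $\otimes$-categories and Segal objects form cartesian fibrations over $\Set$, with base change given by reindexing the homs, and the nerve commutes with base change. A fibrewise localisation of cartesian fibrations is a localisation of total categories \cite[Proposition 2.1.4]{Hinich}. So inverting the bijective-on-objects weak equivalences in $\TCat$ gives the $\infty$-category of Segal objects in $\m C_3$ with varying object set. The weak equivalences of $\TCat$ are exactly the maps whose nerves are fully faithful and essentially surjective. By (c), inverting these gives $\m C_4$.
\end{proof}

\begin{cor}
Every weak 4-category is equivalent to a category enriched in $(\GCat,\otimes)$. The monoids in $(\GCat,\otimes)$ present the $\infty$-category of monoidal weak 3-categories.
\end{cor}
\begin{proof}
The first claim follows from the second assertion of Theorem~\ref{thm:main}. The second claim is its first assertion for a set $S$ with one element.
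\end{proof}

\end{document}
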